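\documentclass{amsart}
\usepackage{amsmath, amssymb, amsfonts, amsthm, hyperref}
\usepackage{a4wide}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Volumes of line bundles and periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volume of a line bundle on a projective variety measures the asymptotic growth of its spaces of sections. It can be irrational and even transcendental, but the classical examples are periods in the sense of Kontsevich and Zagier. In this paper, we show that there is a big line bundle on a smooth projective variety over $\QQ$ whose volume is not a period, and does not become one after multiplication by a power of $\pi$. The proof uses no conjecture on transcendence or on computational complexity.
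\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{section-introduction}

Let $X$ be an irreducible complex projective variety of dimension $n$, and let $L$ be a line bundle on $X$. The {\em volume} of $L$ is the real number
$$\vol(L)=\lim_{m\to\infty}\frac{h^0(X,L^{\otimes m})}{m^n/n!}.$$
In this paper, we show that this number need not be a period.
\smallskip

The volume is the basic numerical invariant of a big line bundle. It depends only on the numerical class of $L$, it is invariant under birational pullback, and it extends to a continuous function on $N^1(X)_\RR$ that is homogeneous of degree $n$ \cite[\S 2.2.C]{Lazarsfeld}.
\smallskip

If $L$ is nef, its volume is the integer $L^n$. The volume is rational if the section ring of $L$ is finitely generated, and also, by Zariski decomposition, if $X$ is a surface. In higher dimensions the arithmetic is richer. Cutkosky \cite{Cutkosky} found an irrational volume on a projective bundle over an abelian surface. Bauer--K\"uronya--Szemberg \cite{BKS} used the same construction to obtain a volume function that is not locally polynomial. K\"uronya--Lozovanu--Maclean \cite{KLM} proved that only countably many numbers are volumes, and that some of these are transcendental. Borntr\"ager--Nickel \cite{BN} realized $\pi$ and many totally real algebraic numbers as volumes.
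\medskip

\noindent {\bf The period question.} A real number is a {\em period} if it is the value of an absolutely convergent integral of a rational function with rational coefficients over a subset of $\RR^d$ defined by polynomial inequalities with rational coefficients \cite{KZ}. The real periods form a countable $\QQ$-algebra $\cP$, which contains $\pi$ and the real algebraic numbers. Each of the volumes above is computed by such an integral. In general, $\vol(L)/n!$ is the Euclidean volume of a Newton--Okounkov body of $L$, and so it is a period as soon as one such body is semialgebraic over $\QQ$. The link with periods was pointed out in \cite{KLM}, and it leads to the following question.

\begin{question}\label{question-period}
Is the volume of a line bundle on a complex projective variety always a period?
\end{question}

A negative answer requires a proof that some number is not a period. This is not known for $e$, for $1/\pi$ or for Liouville's constant. Yoshinaga \cite{Yoshinaga} produced a computable non-period by showing that periods can be approximated in elementary time and then diagonalizing; Tent--Ziegler \cite{TZ} sharpened his bound. We show that a diagonal argument can be carried out inside a single projective variety.

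\begin{theorem}\label{theorem-main}
There exist a smooth, geometrically irreducible projective variety $X$ over $\QQ$ and a big line bundle $L$ on $X$ such that $\vol(L)\notin\cP[1/\pi]$. In particular, $\vol(L)$ is not a period.
\end{theorem}

Let us describe the numbers that occur in the proof. Write $a_+=\max(a,0)$. For positive integers $e$ and $N$, put
\begin{equation}\label{eq-omega}
\omega_e(N)=\iint_{\RR^2}\frac{\bigl(2\delta-\frac1{50}\bigr)_+^3\,\bigl(\frac1{50}-t^2-\delta\bigr)_+^2}{\bigl((N+t)^2+\delta\bigr)^e}\,dt\,d\delta .
\end{equation}
As $N$ grows, this is asymptotic to a positive constant times $N^{-2e}$. By a {\em machine} we mean a deterministic one-tape Turing machine which, on an input of length $n\geq2$, starts at the first cell and is confined to the $n$ input cells, the two end cells being marked. Let $c_M(n)$ be the number of binary words of length $n$ on which the machine $M$ enters its accepting state in fewer than $n^2$ steps. For positive integers $K$ and $e$, put
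\begin{equation}\label{eq-alpha}
\alpha(M,K,e)=\sum_{n\geq2}c_M(n)\,\omega_e\bigl(4^{Kn^3}\bigr).
\end{equation}
In Theorem \ref{theorem-machine}, we show that for every $M$ there are $K$ and $e$ such that $\alpha(M,K,e)$ is a $\QQ$-linear combination of volumes. In Theorem \ref{theorem-diagonal}, we construct an $M$ such that no $\alpha(M,K,e)$ lies in $\cP[1/\pi]$. Thus we obtain a finite list of line bundles, at least one of which satisfies Theorem \ref{theorem-main}. The varieties have very large dimension, and we do not try to estimate it.
\smallskip

The geometric half of the proof rests on translations along elliptic fibrations. On the square of an elliptic curve, they make a volume function periodic, and this lets us turn an integral into a sum over lattice points. Polynomial conditions on the lattice points are then easy to impose. They are not known to simulate a machine efficiently, however. As in the work of Adleman--Manders \cite{AM}, what is missing is a condition on the digits of an integer. We obtain one from the pseudo-automorphisms of a singular hypersurface of multidegree $(2,\dots,2)$ in $(\PP^1)^{10}$. For smooth hypersurfaces, these maps were studied by Cantat--Oguiso \cite{CO}. The device of recording a group element through its action on tangent directions at a fixed point appears in the work of Lesieutre \cite{Lesieutre} and Dinh--Oguiso \cite{DO}.
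\smallskip

The arithmetic half rests on digit extraction, in the manner of the algorithms of Bailey--Borwein--Plouffe \cite{BBP} and Gourdon \cite{Gourdon} for $\pi$. After a period is multiplied by a power of $\pi$, its digits near position $\nu$ in a suitable base are given by a sum modulo one, each term of which can be computed in time polynomial in $\log\nu$. The count $c_M(n)$ can evaluate this sum for $\nu$ of the order of $n^3$, which is where the $n$-th term of \eqref{eq-alpha} affects the digits.
\smallskip

The paper is arranged as follows. In \S\ref{section-ring}, we establish closure properties of volume functions and construct the function that detects lattice points. In \S\ref{section-hypersurface}, we study the hypersurface and its pseudo-automorphisms. In \S\ref{section-sum}, we express $\alpha(M,K,e)$ through volumes. In \S\ref{section-digits}, we prove the digit formula, and in \S\ref{section-diagonal} we construct the machine and deduce Theorem \ref{theorem-main}. The appendix, \S\ref{appendix}, derives the form of periods that we need from a theorem of Ayoub.

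\section{The ring of volume functions}\label{section-ring}

In this section, we show that linear combinations of volume functions can be multiplied and integrated. We then construct a step function and a function concentrated near the integers.
\smallskip

From now on, varieties are projective, geometrically integral and defined over $\QQ$. They may be singular. A {\em volume function} on $\RR^d$ is a function
$$x\longmapsto\vol(L_0+x_1L_1+\dots+x_dL_d),$$
where $L_0,\dots,L_d$ are $\QQ$-Cartier $\QQ$-divisors on a variety. Let $\cV_d$ be the $\QQ$-vector space spanned by these functions. Thus $\cV_0\subset\RR$ is spanned by the volumes of line bundles. The spaces $\cV_d$ are stable under rational affine substitutions, and we write $\cV$ when the variables are understood. Part (2) of the next lemma is Cutkosky's construction \cite{Cutkosky}.

\begin{lemma}\label{lemma-ring}
The following statements hold.
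\begin{enumerate}
\item $\cV_d$ is a ring containing $\QQ[x_1,\dots,x_d]$.
\item If $f\in\cV_{d+1}$ and $a<b$ are rational, then $\int_a^bf(x,t)\,dt\in\cV_d$.
\item If $g\in\QQ[x_1,\dots,x_d]$ has degree at most two, then $g_+^3\in\cV_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a product of varieties of dimensions $n$ and $n'$, the K\"unneth formula gives
$$\vol(L\boxtimes L')=\binom{n+n'}{n}\vol(L)\vol(L').$$
The functions $1$ and $(\pm x_i)_+$ are volume functions on $\PP^1$. This proves (1).
\smallskip

For (2), a change of variable and homogeneity reduce us to $\int_0^1\vol(D+tL)\,dt$, where $L$ is Cartier on a variety of dimension $n$ and $D$ is an affine function of $x$. Let $\xi$ be the tautological class on $\PP(\OO\oplus\OO(L))$. If $mD$ is Cartier, then
$$h^0\bigl(m(\xi+D)\bigr)=\sum_{i=0}^mh^0(mD+iL).$$
Comparison with nearby rational classes shows that $n!\,m^{-n}h^0(mD+\lfloor mt\rfloor L)$ is bounded and tends to $\vol(D+tL)$. Hence $\vol(\xi+D)=(n+1)\int_0^1\vol(D+tL)\,dt$. By continuity, this also holds for real $D$.
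\smallskip

For (3), let $E$ be an elliptic curve. A real symmetric matrix of size $k+1$ defines a class on $E^{k+1}$. Its volume is $(k+1)!$ times the determinant if the matrix is positive semidefinite, and zero otherwise. The matrix $\left(\begin{smallmatrix}I&z\\z^{T}&y\end{smallmatrix}\right)$ therefore shows that $(y-z_1^2-\dots-z_k^2)_+\in\cV$. Write $g=g_1-g_2$, where each $g_i$ is a rational affine function plus a sum of squares of rational linear forms. Then $(y-g_2)_+$ and $(g_1-y)_+=(y-g_1)_+-(y-g_1)$ belong to $\cV$, and
$$g_+^3=6\int(y-g_2)_+\,(g_1-y)_+\,dy .$$
When $x$ stays in a bounded set, the integral can be taken over a fixed interval, and (2) applies.
\end{proof}

In (3) and below, we use the following convention: a function belongs to $\cV_d$ if it agrees on each bounded subset of $\RR^d$ with a linear combination of volume functions. This does not change $\cV_0$, and (1) and (2) remain valid.

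\begin{corollary}\label{cor-step}
Let $g\in\ZZ[x_1,\dots,x_k]$ have degree at most two. There is a function $\theta_g(x,u)\in\cV$ with the following property. If $u>0$, $\mathbf n\in\ZZ^k$ and $|g(x/u)-g(\mathbf n)|\leq\frac14$, then $\theta_g(x,u)=u^6$ if $g(\mathbf n)\geq0$, and $\theta_g(x,u)=0$ otherwise.
\end{corollary}

\begin{proof}
Let $G$ be the quadratic form $u^2\bigl(g(x/u)+\frac14\bigr)$, and put
$$\theta_g=\frac{1000}{6}\sum_{j=0}^3(-1)^{3-j}\binom3j\Bigl(G+\frac{ju^2}{10}\Bigr)_+^3 .$$
If $g(\mathbf n)\geq0$, then $G\geq0$ and the sum is the third difference of a cube. Otherwise $G\leq-u^2/2$, and every term vanishes.
\end{proof}

\begin{lemma}\label{lemma-comb}
Put $\Delta=uy-x^2$. There is a function $h(u,x,y,m)\in\cV$ such that, for $0<m\leq u/50$,
$$h(u,x,y,m)=(2\Delta-mu)_+^3\sum_{n\in\ZZ}\Bigl(m-\frac{(x-nu)^2+\Delta}{u}\Bigr)_+^2 .$$
Where $h\neq0$, exactly one term of the sum is nonzero, and its index satisfies $|x/u-n|<\sqrt{m/2u}$.
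\end{lemma}

\begin{proof}
Let $E$ be an elliptic curve. For a primitive vector $v=(a,b)\in\ZZ^2$, let $C_v\subset E\times E$ be the image of $p\mapsto(ap,bp)$. Then $C_v\cdot C_w=\det(v,w)^2$. We identify a real binary quadratic form $Q$ with the class in the span of these curves for which $Q\cdot C_v=Q(v)$. Take
$$Q(a,b)=ua^2-2xab+yb^2=\frac{(ua-xb)^2+\Delta b^2}{u},$$
so that $Q^2=2\Delta$. Blow up the origin, with exceptional curve $R$. The strict transforms $C_v'$ are pairwise disjoint and have self-intersection $-1$. Define
$$h=(2\Delta-mu)_+^3\,\bigl(\vol(Q-mR)-2\Delta+m^2\bigr).$$

We may assume that $2\Delta>mu$, so that $Q$ is positive definite. Call a primitive vector $v$ {\em short} if $Q(v)<m$. We have $Q(1,0)=u>m$, and $Q(a,b)>2m$ if $|b|\geq2$. If $(n,1)$ is short, then $|x/u-n|<\sqrt{m/2u}\leq\frac1{10}$. Hence, up to sign, there is at most one short vector, and it has the form $(n,1)$.
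\smallskip

By the reduction theory of binary forms, $Q=\sum_{i=1}^3c_iC_{v_i}$ with $c_i\geq0$ and $\det(v_i,v_j)=\pm1$ for $i\neq j$. Put $c=c_1+c_2+c_3$. Then $Q(v_i)=c-c_i$, so $c\geq m$, and
$$Q-mR=\sum_ic_iC'_{v_i}+(c-m)R$$
is effective. If no $v_i$ is short, this class is nonnegative on each of its components. It is then nef, there is no short vector at all, and the volume is $2\Delta-m^2$. Suppose that $v_1$ is short, and put $r=m-Q(v_1)$. Since $c_1-r=c-m\geq0$, the class $Q-mR-rC'_{v_1}$ is effective. It has degree zero on $C'_{v_1}$ and nonnegative degree on $C'_{v_2}$, $C'_{v_3}$ and $R$. It is therefore the positive part of the Zariski decomposition, and the volume is $2\Delta-m^2+r^2$.
\end{proof}

The substitution $(x,y)\mapsto(x+u,\,y+2x+u)$, which shifts the terms of this sum, is induced by translation by a section of an elliptic fibration $E\times E\to E$.

\section{Pseudo-automorphisms of a hypersurface}\label{section-hypersurface}

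In this section, we show that a volume function can test a linear equation whose coefficient is a non-algebraic function of an integer matrix.
\smallskip

Let $\Gamma\subset\operatorname{SL}_2(\ZZ)$ be the group of matrices whose diagonal entries are congruent to $1$ modulo $4$ and whose other entries are even. By Sanov's theorem \cite{Sanov}, it is freely generated by
$$\gamma_1=\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad \gamma_2=\begin{pmatrix}1&0\\2&1\end{pmatrix}.$$
Given three involutions $s_0,s_1,s_2$ of a set, we let $\gamma_1$ act as $s_1s_0$ and $\gamma_2$ as $s_2s_0$.
\smallskip

Choose rational numbers $a_{ij}=a_{ji}$ and $c_i$, for distinct $i,j\in\{0,1,2\}$. Let $s_i$ be the involution of $\QQ^3$ that changes only the coordinate $x_i$, by the rule
\begin{equation}\label{eq-vieta}
x_i\longmapsto-x_i+\sum_{j\neq i}a_{ij}x_j+c_i .
\end{equation}
For a point $p_0\in\QQ^3$ and a linear form $\lambda$ on $\QQ^3$, we call $\varphi(\gamma)=\lambda(\gamma p_0)$ a {\em Vieta function} on $\Gamma$. We fix one for the rest of the section.
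\smallskip

Consider the quadratic form in ten variables
\begin{align*}
q={}&\sum_{i=0}^9x_i^2-\sum_{0\leq i<j\leq2}a_{ij}x_ix_j-x_8\sum_{i=0}^2c_ix_i-x_3\,\lambda(x_0,x_1,x_2)-2x_3x_4\\
&-x_5x_8-2x_5x_6-x_7(x_4-x_3+x_6-x_5)+\mu x_8x_9 ,
\end{align*}
and the vector $p=(p_0,0,0,0,0,0,1,1)$. We choose $\mu\in\QQ$ so that $q(p)=0$. Since $\partial q/\partial x_5$ equals $-1$ at $p$, the point $[p]$ is a smooth point of the quadric $\{q=0\}\subset\PP^9$.
\smallskip

Regard $x_0,\dots,x_9$ as affine coordinates on $(\PP^1)^{10}$, and let $o$ be the origin. Let $X$ be the hypersurface of multidegree $(2,\dots,2)$ defined by $q+q'$, where $q'$ is a general rational linear combination of the monomials of total degree at least three and of degree at most two in each variable. Let $H_i$ be the pullback of $\OO(1)$ from the $i$-th factor.

\begin{lemma}\label{lemma-hypersurface}
The ninefold $X$ and its divisor $F=X\cap\{x_7=0\}$ are normal and geometrically integral. The covering involution $s_i$ of the projection that forgets $x_i$ is an isomorphism in codimension one. It is regular at $o$ and fixes $o$. Moreover,
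$$s_i^*H_i=-H_i+2\sum_{j\neq i}H_j,\qquad s_i^*H_j=H_j\quad(j\neq i).$$
\end{lemma}

\begin{proof}
The linear system spanned by $q$ and the monomials allowed in $q'$ has $o$ as its only base point. By Bertini's theorem, $X$ is smooth away from $o$. It is a connected hypersurface, so it is normal and integral. The same argument applies to $F$.
\smallskip

Write the equation of $X$ as $A_2x_i^2+A_1x_i+A_0$. The three coefficients are independent general members of linear systems on $(\PP^1)^9$ with no base point other than the origin, and $A_2(0)=1$. Their common zero locus thus has codimension at least three. Over its complement, the projection is a finite flat double cover. So $s_i$ is an automorphism outside a subset of codimension at least two. Near $o$, it is given by $x_i\mapsto-x_i-A_1/A_2$. Finally, $H_i+s_i^*H_i$ is the pullback of the image $\{A_2=0\}$ of the divisor $\{x_i=\infty\}$.
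\end{proof}

For $\gamma\in\Gamma$ and $k,l\in\ZZ$, consider the pseudo-automorphism
$$\beta=\beta(\gamma,k,l)=s_7\circ(s_6s_5)^{l}\circ(s_4s_3)^{k}\circ\gamma .$$
The maps $s_4s_3$ and $s_6s_5$ are translations along the genus one fibrations that forget $(x_3,x_4)$ and $(x_5,x_6)$. We compute the action of $\beta$ on the tangent space at $o$ and on divisor classes.

\begin{lemma}\label{lemma-actions}
The following statements hold.
\begin{enumerate}
\item The coordinate $x_7$ of the vector $d_o\beta(p)$ equals $k\varphi(\gamma)+l$.
\item Let $B$ be the matrix of $\beta^*$ in the basis $H_0,\dots,H_9$. The entries of $B$ and $B^{-1}$ are polynomials with rational coefficients in $k$, $l$ and the entries of $\gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differential of $s_i$ sends $x_i$ to $-x_i$ minus the coefficient of $x_i$ in $q-x_i^2$, and fixes the other coordinates. As long as $x_3=0$ and $x_8=1$, the maps $s_0,s_1,s_2$ act by \eqref{eq-vieta}. So after $\gamma$ is applied, $\lambda(x_0,x_1,x_2)=\varphi(\gamma)$. Next, $s_3$ and $s_4$ act by $x_3\mapsto-x_3+2x_4+\varphi(\gamma)$ and $x_4\mapsto-x_4+2x_3$. By induction in both directions, $(s_4s_3)^k$ takes $(x_3,x_4)=(0,0)$ to $(k^2,k^2+k)\varphi(\gamma)$. In the same way, $(s_6s_5)^l$ takes $(x_5,x_6)=(0,0)$ to $(l^2,l^2+l)$. Finally, $s_7$ replaces $x_7=0$ by $x_4-x_3+x_6-x_5$. This proves (1).
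\smallskip

For (2), put $\rho_i=s_i^*H_i-H_i$. Then $s_i^*\rho_i=-\rho_i$, and $s_i^*\rho_j=\rho_j+2\rho_i$ for $j\neq i$. The product of two distinct reflections $s_i^*,s_j^*$ is unipotent on the span of $\rho_i,\rho_j$ and trivial on the quotient. Its powers are therefore polynomial in the exponent.
\smallskip

It remains to treat $\gamma$. The space $\QQ^{10}$ is the direct sum of the span of $\rho_0,\rho_1,\rho_2$ and the span of $H_3,\dots,H_9$, and $\Gamma$ acts trivially on the second summand. Put
$$J_0=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad J_1=\begin{pmatrix}1&-2\\0&-1\end{pmatrix},\qquad J_2=\begin{pmatrix}1&0\\2&-1\end{pmatrix}.$$
Identify the first summand with the matrices of trace zero by sending $\rho_0,\rho_1,\rho_2$ to $-J_0,J_1,J_2$. For the form $\tr(ZZ')$, these have norm $2$ and mutual products $-2$. Hence $s_i^*$ becomes the reflection $Z\mapsto-J_iZJ_i$. Since $J_1J_0=\gamma_1$ and $J_2J_0=\gamma_2$, the map $\gamma^*$ becomes $Z\mapsto\gamma^{-1}Z\gamma$. This map and its inverse are polynomial in the entries of $\gamma$.
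\end{proof}

\begin{proposition}\label{prop-test}
There are a vector $z_0\in\ZZ^{10}$ and a function $\Phi(z,u)\in\cV$, where $z\in\RR^{10}$, with the following property. Let $B$ be the matrix attached to $(\gamma,k,l)$. If $u>0$ and $\|B^{-1}(z/u)-z_0\|_\infty\leq1$, then
$$\Phi(z,u)=\begin{cases}u^9&\text{if }k\varphi(\gamma)+l=0,\\ 0&\text{otherwise.}\end{cases}$$
\end{proposition}

\begin{proof}
Let $X'$ be the blow-up of $X$ at $o$. Its exceptional divisor $E_0$ is the quadric $\{q=0\}$, so $X'$ is smooth at $[p]$. Let $E_1$ be the exceptional divisor of the blow-up of $X'$ at $[p]$. Identify $z$ with $\sum z_iH_i$. Fix an integer $\kappa$ greater than five times the degree of $F$ in the Segre embedding, and put $z_0=\kappa H_7+4\sum H_i$ and
$$\Phi(z,u)=u^9-\vol\bigl(z-(\kappa+1)uE_0\bigr)+\vol\bigl(z-(\kappa+1)uE_0-uE_1\bigr).$$
By homogeneity and continuity, we may assume that $u=1$ and that $z$ is rational. Then $z=\beta^*D$, where $D=\kappa H_7+\sum d_iH_i$ and $3\leq d_i\leq5$.
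\smallskip

Let $\fm$ be the ideal of $o$, and let $m$ be large and divisible. Put
$$V_m=H^0\bigl(X,\fm^{(\kappa+1)m}\otimes\OO(mD)\bigr)=H^0\bigl(X',m(D-(\kappa+1)E_0)\bigr).$$
Since $\beta$ is an isomorphism in codimension one and a local isomorphism at $o$, pullback identifies $V_m$ with the corresponding space for $z$. It takes the order of vanishing at the smooth point $p'=[d_o\beta(p)]$ of $X'$ to the order at $[p]$. So $1-\Phi(z,1)$ is the limit of $9!\,m^{-9}$ times the rank of the evaluation map
\begin{equation}\label{eq-evaluation}
V_m\longrightarrow\OO_{X',p'}/\fm_{p'}^m .
\end{equation}

Suppose that $k\varphi(\gamma)+l\neq0$. By Lemma \ref{lemma-actions}, $p'$ lies in the chart of $X'$ with coordinate functions $x_7$ and $x_j/x_7$, $j\neq7$. The space $V_m$ contains $x_7^{\kappa m}f$ for every monomial $f$ of degree between $m$ and $2m$. Dividing by the local generator $x_7^{(\kappa+1)m}$, we obtain every monomial of degree at most $m$ in the coordinate functions of the chart. Hence \eqref{eq-evaluation} is surjective, and $\Phi(z,1)=0$.
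\smallskip

Suppose that $k\varphi(\gamma)+l=0$, and let $s\in V_m$. The class $H_7$ is trivial on $F$. By B\'ezout's theorem and the choice of $\kappa$, a section of $m\sum d_iH_i$ on $F$ that lies in $\fm^{\kappa m}$ is zero. Hence $s=x_7s_1$ for a section $s_1$ of $mD-H_7$. Since $x_7$ is not a zero divisor in the associated graded ring $\CC[x_0,\dots,x_9]/(q)$, the section $s_1$ lies in $\fm^{(\kappa+1)m-1}$. Repeating the argument, we get $s=x_7^ms_m$ with $s_m$ in $\fm^{\kappa m}$. As a section of $H_7-E_0$ on $X'$, the function $x_7$ vanishes at $p'$. Hence \eqref{eq-evaluation} is zero, and $\Phi(z,1)=1$.
\end{proof}

\section{Sums over lattice points}\label{section-sum}

In this section, we show that certain sums over lattice points lie in $\cV_0$. We then write $\alpha(M,K,e)$ as such a sum.
\smallskip

An {\em admissible system} in integer variables $\mathbf n=(n_1,\dots,n_r)$ is a finite list of conditions of the following two kinds:
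\begin{enumerate}
\item inequalities $g(\mathbf n)\geq0$, where $g$ is a polynomial with integer coefficients;
\item {\em tests} of the form ``$\gamma\in\Gamma$ and $k\varphi(\gamma)+l=0$'', where $\varphi$ is a Vieta function, and $k$, $l$ and the entries of $\gamma$ are polynomials in $\mathbf n$ with integer coefficients.
\end{enumerate}
Different tests may use different Vieta functions. A polynomial equation counts as two inequalities.

\begin{proposition}\label{prop-sum}
Let $S\subset\ZZ^r$ be the solution set of an admissible system. Suppose that there is an integer $C$ such that $n_1\geq2$ and $|n_i|\leq n_1^C$ on $S$ for all $i$. Then there are positive integers $K$ and $e$ such that
$$\sum_{\mathbf n\in S}\omega_e(n_1^K)\in\cV_0 .$$
\end{proposition}

\begin{proof}
We first enlarge the system without changing its solutions. Add the inequalities $n_1\geq2$ and $|n_i|\leq n_1^C$. For each test, express the condition $\gamma\in\Gamma$ by equations, using new variables for the quotients in the congruences. Add variables and equations for the entries of $B^{-1}$ and of $Bz_0$; this is possible by Lemma \ref{lemma-actions}. Add variables for monomials until all the inequalities have degree at most two. Each new variable is determined by the old ones and is bounded by a power of $n_1$. Finally, add variables for $n_1^2,\dots,n_1^K$, and write $N=n_1^K$. For large $K$, the inequalities alone imply that every variable is at most $N$ in absolute value. We keep the notation $n_1,\dots,n_r$ for the enlarged list. Adding a variable equal to zero, we may assume that $r$ is even.
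\smallskip

Introduce one further variable $n_0$ and the two inequalities $\pm(n_0-N)\geq0$. Let $\epsilon>0$ be a small rational number. Consider the product
$$\Psi=(\epsilon u^2-m)_+^3\cdot h\Bigl(u,x_0,y_0,\frac u{50}\Bigr)\cdot\prod_{i=1}^rh(u,x_i,y_i,m)\cdot\prod_g\theta_g(x,u)\cdot\prod_{\text{tests}}\Phi(z,u).$$
Here $g$ runs over the inequalities. In the factor of a test, $z$ consists of the ten coordinates $x_i$ whose variables $n_i$ are the entries of $Bz_0$. We integrate $\Psi$ over the box
$$0\leq u,m,y_0\leq1,\qquad |x_i|\leq2\quad(0\leq i\leq r),\qquad 0\leq y_i\leq2\quad(1\leq i\leq r).$$
By Lemma \ref{lemma-ring}, the integral lies in $\cV_0$. Let us compute it.
\smallskip

Take an interior point of the box at which the first factor and the factors $h$ are nonzero. Then $m<\epsilon u^2\leq u/50$. Lemma \ref{lemma-comb} gives integers $n_0,\dots,n_r$ with
$$|x_0/u-n_0|<\tfrac1{10},\qquad |x_i/u-n_i|<\sqrt{\epsilon u}\quad(i\geq1).$$
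Also $x_i^2<uy_i$, so $|x_i/u|<\sqrt{2/u}$. For each quadratic polynomial $g$ in $n_1,\dots,n_r$ it follows that $|g(x/u)-g(\mathbf n)|=O(\sqrt\epsilon)$, with a constant depending only on $g$. For small $\epsilon$, Corollary \ref{cor-step} therefore applies to all our inequalities, including the two that involve $n_0$. So $\Psi$ vanishes unless $\mathbf n$ satisfies them all, in which case each $\theta_g$ equals $u^6$.
\smallskip

Suppose that $\mathbf n$ satisfies them. Then $n_0=N\geq2$, and $x_0^2<uy_0<u$ gives $\sqrt u<(N-\frac1{10})^{-1}$. Hence $|x_i/u-n_i|<2\sqrt\epsilon/N$ for $i\geq1$. The entries of each matrix $B^{-1}$ are at most $N$ in absolute value, so
$$\|B^{-1}(z/u)-z_0\|_\infty\leq20\sqrt\epsilon\leq1 .$$
By Proposition \ref{prop-test}, $\Psi$ vanishes unless $\mathbf n$ passes all the tests, in which case each $\Phi$ equals $u^9$.
\smallskip

The integral is thus a sum of nonnegative contributions, one for each $\mathbf n\in S$. Fix $\mathbf n$, together with $u<(N-\frac1{10})^{-2}$ and $m<\epsilon u^2$. For $i\geq1$, on the support of the $n_i$-th term of $h(u,x_i,y_i,m)$ we have
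$$0<y_i\leq(N\sqrt u+\sqrt\epsilon)^2+\epsilon<2,\qquad x_i^2<2u .$$
So the whole support lies in the box. The substitution $x_i=n_iu+t\sqrt{mu}$, $\Delta=mu\delta$ shows that the integral of this term over $(x_i,y_i)$ equals
$$m^{13/2}u^{7/2}\iint(2\delta-1)_+^3(1-t^2-\delta)_+^2\,dt\,d\delta .$$
The last integral is a positive rational multiple of $\sqrt2$. As $r$ is even, integration over $m$ and over all $(x_i,y_i)$ with $i\geq1$ produces a positive rational multiple of a power of $u$, independent of $\mathbf n$.
\smallskip

In the remaining factor, substitute $x_0=(N+t)u$ and $\Delta=u^2\delta$. Then $h\,dx_0\,dy_0$ becomes $u^{10}\,dt\,d\delta$ times the numerator in \eqref{eq-omega}. The only constraint imposed by the box is $y_0=u\bigl((N+t)^2+\delta\bigr)\leq1$. Integrating over $u$, we obtain $c\,\omega_e(N)$, where the positive rational number $c$ and the positive integer $e$ do not depend on $\mathbf n$.
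\end{proof}

Let $\cD(n,W,Y)$ denote the following relation among integers:
$$n\geq0,\qquad W=4^n,\qquad Y=\sum_{i=0}^{n-1}\varepsilon_i4^i\ \text{ with all }\varepsilon_i\in\{0,1\}.$$

\begin{lemma}\label{lemma-digits}
There are Vieta functions $\varphi_1,\dots,\varphi_4$ such that, for integers $n,W,Y$, the relation $\cD(n,W,Y)$ holds if and only if there are $\gamma\in\Gamma$ and $Z\in\ZZ$ with
\begin{equation}\label{eq-tests}
\varphi_1(\gamma)=n,\qquad\varphi_2(\gamma)=W,\qquad\varphi_3(\gamma)=Y,\qquad W\varphi_4(\gamma)=Z .
\end{equation}
The pair $(\gamma,Z)$ is then unique, and $Z$ and the entries of $\gamma$ are bounded by a fixed polynomial in $W$.
\end{lemma}

\begin{proof}
For the first three functions, take $a_{12}=-2$, $a_{01}=a_{02}=a$ and $c_0=0$ in \eqref{eq-vieta}. Put $w=x_1+x_2$. Then $s_0$ sends $x_0$ to $-x_0+aw$, and for $i=1,2$ the map $s_i$ sends $w$ to $-w+ax_0+c_i$.
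\smallskip

If $a=2$, then $\gamma_i$ adds $c_i$ to the form $w-x_0$. Taking $c_1=c_2=1$ and $p_0=0$, we obtain the total exponent sum $\varphi_1:\Gamma\to\ZZ$. If $a=5/2$, then $\gamma_i$ transforms the form $\lambda=2w-x_0$ into $4\lambda+2c_i$. Taking $c_1=c_2=0$ and $\lambda(p_0)=1$, we obtain $\varphi_2=4^{\varphi_1}$. Taking $c_1=0$, $c_2=\frac12$ and $p_0=0$, we obtain a function $\varphi_3$ that maps the words of length $n$ in $\gamma_1,\gamma_2$, without inverses, bijectively onto the numbers $Y$ satisfying $\cD(n,4^n,Y)$.
\smallskip

For $\varphi_4$, take all $a_{ij}$ and all $c_i$ equal to $\frac12$, with $p_0=0$ and $\lambda=x_0+x_1+x_2$. Apply a reduced word of length $\ell\geq1$ in $s_0,s_1,s_2$ to $p_0$. By induction, all coordinates lie in $\ZZ[\frac12]$, the one changed last has $2$-adic valuation $-\ell$, and the other two have larger valuation. So if $\gamma\neq1$ has reduced length $\ell(\gamma)$ in the $s_i$, then $\varphi_4(\gamma)$ has valuation $-\ell(\gamma)$.
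\smallskip

The first two equations in \eqref{eq-tests} give $W=4^n$, and hence $n\geq0$. The last one can then be solved for $Z$ exactly when $\ell(\gamma)\leq2n$. If we identify $s_1$ with $s_2$, then $\gamma$ maps to the element $(s_1s_0)^n$ of the infinite dihedral group, which has length $2n$. So $\ell(\gamma)\leq2n$ exactly when $\gamma$ is a product of $n$ factors $s_1s_0$ or $s_2s_0$. This proves the equivalence and the uniqueness. The bounds hold because $\gamma$ and $\varphi_4(\gamma)$ grow at most exponentially with $n$.
\end{proof}

We may therefore use $\cD$ in Proposition \ref{prop-sum}. The encoding of a computation by digits in the next proof follows Jones--Matiyasevich \cite{JM}.

\begin{theorem}\label{theorem-machine}
For every machine $M$, there are positive integers $K$ and $e$ such that $\alpha(M,K,e)\in\cV_0$.
\end{theorem}

\begin{proof}
Describe a tape cell by a fixed number of bits: one for each end mark, one for each state, indicating that the head is on the cell in that state, and several for the tape symbol. We encode the input symbols $0$ and $1$ as $(0,0,\dots,0)$ and $(1,0,\dots,0)$. We let halting configurations repeat forever.
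\smallskip

For an input of length $n\geq2$, write the configurations at the times $0,\dots,n^2-1$ one after another. This gives a sequence $\sigma_0,\dots,\sigma_{n^3-1}$ of bit vectors. With $\sigma_{-1}=0$, it satisfies
\begin{equation}\label{eq-rule}
\sigma_{i+n}=\Lambda(\sigma_{i-1},\sigma_i,\sigma_{i+1})
\end{equation}
for a fixed Boolean map $\Lambda$, which ignores a neighbor that lies across an end mark. For each bit position $a$, put $U_a=\sum_i\sigma_i^{(a)}4^i$.
\smallskip

We use variables $T,n,W,Y,U_a$, with $T$ in the role of $n_1$, and impose
$$n\geq2,\qquad\cD(n,W,Y),\qquad\cD(n^3,T,U_a)\ \text{ for all }a .$$
The digits of $Y$ are the input. The $a$-th bits of the initial configuration then form a number $I_a$ equal to $0$, $1$, $Y$ or $W/4$. The two shifts of $U_a$ are $4U_a$ and the number $U_a'$ determined by $0\leq U_a-4U_a'\leq1$.
\smallskip

Consider the numbers $U$ with $\cD(n^3+1,4T,U)$. The digitwise negation of $U$ is $(4T-1)/3-U$. For two such numbers, the equation $U+V=2V_1+V_2$ has a unique solution in numbers $V_1,V_2$ of the same kind, since no carries occur, and $V_1$ is the digitwise conjunction of $U$ and $V$. So with finitely many further variables, all uniquely determined, we obtain numbers $\Lambda_a$ whose $i$-th digit is the $a$-th bit of $\Lambda(\sigma_{i-1},\sigma_i,\sigma_{i+1})$. The initial condition and \eqref{eq-rule} are together equivalent to
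$$U_a\equiv I_a+W\Lambda_a\pmod T\quad\text{for all }a .$$
We write these as equations, with variables for the quotients. Finally, we require $U_a\geq1$ for the bit $a$ of the accepting state.
\smallskip

By Lemma \ref{lemma-digits}, this yields an admissible system. It has exactly $c_M(n)$ solutions with a given value of $n$. For each of them $T=4^{n^3}$, and all the variables are bounded by a fixed power of $T$. The theorem follows from Proposition \ref{prop-sum}.
\end{proof}

\section{The digits of a period}\label{section-digits}

In this section, we prove the digit formula. Let $\cC$ be the set of numbers
\begin{equation}\label{eq-cube}
\int_{[0,1]^d}\frac{P(z)}{Q(z)}\,dz,\qquad P,Q\in\ZZ[z_1,\dots,z_d],\quad Q>0\text{ on }[0,1]^d ,
\end{equation}
where $d\geq1$ is arbitrary. We call $(P,Q)$ a {\em presentation} of the number. By Tarski's decision procedure, presentations can be effectively enumerated. The set $\cC$ is a $\QQ$-subalgebra of $\cP$, and sums and products can be computed on presentations. It contains $\pi=\int_0^14\,dz/(1+z^2)$. The substitution $t=(2z_1-1)/10$, $\delta=\frac1{100}+z_2(\frac1{100}-t^2)$ gives a presentation of $\omega_e(N)$. The following fact is proved in \S\ref{appendix}.

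\begin{proposition}\label{prop-cube}
For every $x\in\cP[1/\pi]$, there is an integer $k\geq0$ such that $\pi^kx\in\cC$.
\end{proposition}

The next lemma is a classical approximation argument of Kantorovich; see \cite{Ferguson}.

\begin{lemma}\label{lemma-approximation}
Given $Q$ as in \eqref{eq-cube}, one can compute an integer $D\geq2$ and a polynomial $Y\in\ZZ[z]$ such that $|D-QY|\leq\frac12$ on $[0,1]^d$.
\end{lemma}

\begin{proof}
Let $D$ be twice the product of the values of $Q$ at the vertices of the cube, and put $f=D/Q$. For $a\in\{0,\dots,n\}^d$, put $b_a=\prod_iz_i^{a_i}(1-z_i)^{n-a_i}$ and $\binom na=\prod_i\binom n{a_i}$. The Bernstein polynomials $\sum_af(a/n)\binom nab_a$ converge uniformly to $f$. Round each coefficient of $b_a$ down to an integer. Nothing changes when $a/n$ is a vertex. For all other $a$, we have $\binom na\geq n$. Since $\sum_a\binom nab_a=1$, the total change is at most $1/n$. So any large $n$ gives a suitable $Y$, and Tarski's procedure finds one.
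\end{proof}

\begin{proposition}\label{prop-extraction}
From a presentation of $x\in\cC$, one can compute integers $D\geq2$ and $A$ and an algorithm with the following properties. For an integer $\nu\geq4$, let $J_\nu$ be the set of binary words of length $\lceil\log_2\nu\rceil^A$. Given $\nu$ in binary and $j\in J_\nu$, the algorithm computes a rational number $f(\nu,j)\in[0,1)$ in time polynomial in $\log\nu$. Moreover,
$$\operatorname{dist}\Bigl(D^\nu x-\sum_{j\in J_\nu}f(\nu,j),\ \ZZ\Bigr)\leq A\,2^{-\nu}.$$
The polynomial bounding the time can also be computed from the presentation.
\end{proposition}

\begin{proof}
Take $D$ and $Y$ from Lemma \ref{lemma-approximation}, and put $Z=D-QY$. Consider the polynomial
$$G=PY\sum_{i=0}^{\nu-1}D^{\nu-1-i}Z^i=\frac PQ\,(D^\nu-Z^\nu).$$
It has integer coefficients $G_a$, and its degree in each variable is at most an explicit $L=O(\nu)$. By repeated squaring of a $2\times2$ matrix, $G$ can be evaluated in any commutative ring with $O(\log\nu)$ operations. Since $|Z|\leq\frac12$ on the cube,
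$$D^\nu x=\sum_{a\in\{0,\dots,L\}^d}\frac{G_a}{M_a}+O(2^{-\nu}),\qquad M_a=\prod_i(a_i+1).$$
Let $p^v$ run over the prime powers exactly dividing $M_a$, and let $w_p$ be the inverse of $M_a/p^v$ modulo $p^v$. Then
$$\frac{G_a}{M_a}\equiv\sum_p\frac{w_pG_a}{p^v}\pmod 1 .$$
It remains to write $G_a$ modulo $p^v$ as a sum of easily computed terms.
\smallskip

Put $\ell=\lceil\log_2(L+2)\rceil$, and let $r$ be the least prime not dividing $p\prod_{i=1}^\ell(p^i-1)$. Since $p\leq L+1$, Chebyshev's estimate gives $r=O(\ell^3)$. The order $s$ of $p$ modulo $r$ exceeds $\ell$, so $p^s-1>L$. The ring
$$R=(\ZZ/p^v)[t]/(1+t+\dots+t^{r-1})$$
is a product of $(r-1)/s$ local rings with residue field $\mathbb F_{p^s}$. Let $\Omega$ be the group of solutions of $\zeta^{p^s-1}=1$ in $R$. By Hensel's lemma, it is a product of cyclic groups of order $p^s-1$, one for each local factor, and each maps injectively to the residue field. Hence $|\Omega|=(p^s-1)^{(r-1)/s}$ is a unit in $R$, and $\sum_{\zeta\in\Omega}\zeta^i=0$ for $0<|i|\leq L$. Therefore
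$$G_a\equiv\sum_{\zeta\in\Omega^d}\bigl[\,|\Omega|^{-d}G(\zeta)\zeta^{-a}\,\bigr]\pmod{p^v},$$
where the bracket denotes the coefficient of $1$ in the basis $1,t,\dots,t^{r-2}$ of $R$.
\smallskip

The triples $(a,p,\zeta)$ can be encoded, one word for each, by elements of $J_\nu$ for a suitable $A$. Valid codes can be recognized in time polynomial in $\log\nu$; for the primality of $p$, we use \cite{AKS}. For a valid code $j$, let $f(\nu,j)$ be the fractional part of $w_p/p^v$ times the bracket above. For all other words, let $f(\nu,j)=0$. Each step takes a number of ring operations polynomial in $\log\nu$, on elements whose size is polynomial in $\log\nu$, and all the implied constants are effective.
\end{proof}

\section{The diagonal argument}\label{section-diagonal}

In this section, we construct the machine and prove Theorem \ref{theorem-main}. The machine treats one candidate period at a time, at very sparse input lengths, by delayed diagonalization as in Ladner \cite{Ladner}. We will use the estimate
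\begin{equation}\label{eq-asymptotic}
\omega_e(N)=\omega_*N^{-2e}\bigl(1+O(1/N)\bigr).
\end{equation}
Here $\omega_*$ is the integral of the numerator in \eqref{eq-omega}, a positive rational number, and the implied constant can be computed from $e$.

\begin{lemma}\label{lemma-stage}
Given positive integers $K,e$, an integer $k\geq0$ and a presentation of $x\in\cC$, one can compute an integer $n_*$ and a decision procedure for a set of binary words with the following properties for all $n\geq n_*$.
\begin{enumerate}
\item A word of length $n$ in the set is zero after its first $n^{1/10}$ letters. Given these letters and $n$ in binary, a fixed universal machine decides membership in at most $n^{1/10}$ steps.
\item Let $c(n)$ be the number of words of length $n$ in the set. For any integers $c_{n'}$ with $0\leq c_{n'}\leq2^{n'}$,
$$\pi^k\Bigl(c(n)\,\omega_e\bigl(4^{Kn^3}\bigr)+\sum_{n'\geq2n}c_{n'}\,\omega_e\bigl(4^{Kn'^3}\bigr)\Bigr)\neq x .$$
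\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-extraction} to $x$. Put $b=2^{\lceil\sqrt{\log_2n}\,\rceil}$. This grows faster than every power of $\log n$ and more slowly than every positive power of $n$. Write $\omega=\omega_e(4^{Kn^3})$.
\smallskip

For large $n$, we can compute an integer $\nu$ with $n\leq\nu=O(n^3)$ and a rational number $\tilde\eta$ such that $\eta=D^\nu\pi^k\omega$ satisfies
$$2^{-2b}\leq\tilde\eta\leq2^{-b},\qquad|\eta/\tilde\eta-1|\leq2^{-b}.$$
This takes time polynomial in $b$. Indeed, by \eqref{eq-asymptotic},
$$\log\eta=\nu\log D+k\log\pi+\log\omega_*-2eKn^3\log4+O(4^{-n^3}),$$
so we only need four fixed logarithms and one exponential, to $O(b)$ bits.
\smallskip

Adjoin a symbol $*$ to $J_\nu$, and put $f(\nu,*)=\frac12$. The words of length $n$ in our set are the codes, padded with zeros, of the pairs $(j,i)$ with
$$j\in J_\nu\cup\{*\},\qquad 0\leq i<\lfloor f(\nu,j)/\tilde\eta\rfloor .$$
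We use one code for each pair. The length of a code and the time needed to check it are bounded by a computable polynomial in $b$. So (1) holds for large $n$.
\smallskip

We have $c(n)=\sum_j\lfloor f(\nu,j)/\tilde\eta\rfloor$, and hence
$$\Bigl|\eta\,c(n)-\frac12-\sum_{j\in J_\nu}f(\nu,j)\Bigr|\leq3\,(|J_\nu|+1)\,2^{-b}.$$
The right side tends to zero, since $\log|J_\nu|$ is polynomial in $\log n$. For large $n$, it is less than $\frac1{10}$, and so is $A2^{-\nu}$. By \eqref{eq-asymptotic}, for large $n$ we also have
$$D^\nu\pi^k\sum_{n'\geq2n}2^{n'}\omega_e\bigl(4^{Kn'^3}\bigr)\leq D^\nu\pi^k\omega=\eta<\frac1{10}.$$
Multiply the difference of the two sides in (2) by $D^\nu$. The result is within $\frac3{10}$ of an element of $\frac12+\ZZ$, so it is not zero. All these estimates are effective, and they give a computable $n_*$.
\end{proof}

\begin{theorem}\label{theorem-diagonal}
There is a machine $M$ such that $\alpha(M,K,e)\notin\cP[1/\pi]$ for all positive integers $K$ and $e$.
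\end{theorem}

\begin{proof}
Effectively enumerate the tuples $(K,e,k,P,Q)$, where $K,e\geq1$, $k\geq0$ and $(P,Q)$ is a presentation. We describe a computation in stages, which produces integers $n_1<n_2<\cdots$ and a set of words of each length $n_s$. Let $c(n_s)$ be the size of this set.
\smallskip

At stage $s$, take the $s$-th tuple. Compute $c(n_1),\dots,c(n_{s-1})$ by listing words, and compute a presentation of
$$x=\int_{[0,1]^d}\frac PQ\,dz-\pi^k\sum_{i<s}c(n_i)\,\omega_e\bigl(4^{Kn_i^3}\bigr).$$
Compute the integer $n_*$ and the decision procedure of Lemma \ref{lemma-stage} for $(K,e,k,x)$. Then wait for $n_*$ further steps and end the stage. If $t_s$ is the total number of steps taken so far, put $n_s=2^{t_s}$, and take the words of length $n_s$ accepted by this procedure. Note that $n_s\geq n_*$ and $n_{s+1}\geq2n_s$.
\smallskip

On an input of length $n$, the machine $M$ first writes $n$ in binary on an auxiliary track, which takes $O(n\log n)$ steps. It then simulates $\lfloor\log_2n\rfloor$ steps of the computation above, to find out whether $n$ is one of the $n_s$. If not, it rejects. If so, it checks the padding and runs the decision procedure of stage $s$. For large $n$, all of this fits on the $n$ cells and takes fewer than $n^2$ steps. The machine rejects if it runs out of space. So, with finitely many exceptions, $c_M(n)=c(n)$ when $n$ is one of the $n_s$, and $c_M(n)=0$ otherwise. Consequently, $\alpha(M,K,e)$ differs by a period from
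$$\alpha=\sum_{s\geq1}c(n_s)\,\omega_e\bigl(4^{Kn_s^3}\bigr).$$

Suppose that $\alpha\in\cP[1/\pi]$. By Proposition \ref{prop-cube}, $\pi^k\alpha$ has a presentation $(P,Q)$ for some $k$. At the stage $s$ that treats $(K,e,k,P,Q)$, we then have
$$\pi^k\sum_{i\geq s}c(n_i)\,\omega_e\bigl(4^{Kn_i^3}\bigr)=x .$$
This contradicts Lemma \ref{lemma-stage}(2).
\end{proof}

We can now answer Question \ref{question-period}.

\begin{proof}[Proof of Theorem \ref{theorem-main}]
Let $M$ be the machine of Theorem \ref{theorem-diagonal}. By Theorem \ref{theorem-machine}, some $\alpha(M,K,e)$ is a finite $\QQ$-linear combination of volumes of $\QQ$-Cartier divisors on varieties over $\QQ$. Since $\cP[1/\pi]$ is a $\QQ$-vector space, one of these volumes lies outside it. Pull the divisor back to a resolution of singularities over $\QQ$, and clear its denominators. This multiplies the volume by a positive integer. The resulting line bundle has nonzero volume, so it is big.
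\end{proof}

\begin{remark}
Taking products with $(\PP^1,\OO(1))$ gives examples in every sufficiently large dimension. No Newton--Okounkov body of such a line bundle, for any admissible flag on any birational model, is semialgebraic over the real algebraic numbers.
\end{remark}

\section{Appendix: Periods as integrals of rational functions}\label{appendix}

In this appendix, we prove Proposition \ref{prop-cube}. We use the following consequence of Ayoub's presentation of the ring of periods \cite[\S 2.2]{Ayoub}.

\begin{theorem}[Ayoub]\label{theorem-ayoub}
For every $x\in\cP[1/\pi]$, there are integers $k\geq0$ and $d\geq1$ and a function $f$, holomorphic near the closed unit polydisc in $\CC^d$ and algebraic over $\QQ(z_1,\dots,z_d)$, such that
$$(2\pi i)^kx=\int_{[0,1]^d}f(z)\,dz .$$
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop-cube}]
Take $k$ and $f$ as in Theorem \ref{theorem-ayoub}, and fix $a\in[0,1]^d$. The holomorphic germs at $a$ that are algebraic over $\QQ(z)$ form the strict henselization of $\QQ[z]$ at $a$. So the germ of $f$ lies in a standard \'etale $\QQ[z]$-algebra. In other words, there are a polynomial $p(z,y)\in\QQ[z,y]$, a holomorphic germ $y(z)$ that is a simple root of $p(z,\cdot)$, and a rational function $R\in\QQ(z,y)$ regular at $(a,y(a))$, such that $f(z)=R(z,y(z))$. By the residue theorem,
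$$2\pi i\,f(z)=\oint R(z,y)\,\frac{\partial p/\partial y}{p}\,dy$$
for all $z$ near $a$, where the contour is a small fixed square around $y(a)$ with vertices in $\QQ(i)$.
\smallskip

By compactness, $[0,1]^d$ can be divided into finitely many cubes with rational vertices, on each of which such a formula holds. Parametrize these cubes and the sides of the squares linearly. Then $(2\pi i)^{k+1}x$ becomes a finite sum of integrals over $[0,1]^{d+1}$ of quotients of polynomials with coefficients in $\QQ(i)$, whose denominators have no zero on the cube. Multiplying each numerator and denominator by the conjugate of the denominator, we see that the real and imaginary parts of $(2\pi i)^{k+1}x$ lie in $\cC$. Hence $\pi^{k+1}x\in\cC$.
\end{proof}

\end{document}
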